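\documentclass{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bO}{\mathcal{O}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\C}{\mathbb{C}}

\title{Uniform asymptotics and exact confinement of poles for rational Painlev\'e-II functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Buckingham and Miller showed that the rescaled poles of the rational Painlev\'e-II functions fill a curvilinear triangle in the limit of large degree, and they found asymptotic formulae in shrinking neighborhoods of its edges and corners. We prove that the poles lie strictly inside this triangle for every degree. We locate all of the poles with a uniform error estimate, and we give one asymptotic formula that holds on the whole closed triangle, at any depth from an edge and through the poles, with an error that degrades only at the Painlev\'e-I scale near a corner. There we sharpen the tritronqu\'ee approximation and extend it through its poles to a growing domain. A further consequence is a new proof of the Dubrovin conjecture. The method is quasiconformal surgery for a quartic oscillator, combined with a length-area inequality.
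\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the rational solutions of the inhomogeneous Painlev\'e-II equation
\begin{equation}\label{PII}
u''=2u^3+tu+n.
\end{equation}
There is exactly one for each integer $n$; see \cite{MS} for a survey. For $n\ge1$ it is $u_n=(\log(Q_{n-1}/Q_n))'$, where the Yablonskii-Vorob'ev polynomials are generated by
\[
Q_0=1,\qquad Q_1=t,\qquad Q_{n+1}Q_{n-1}=tQ_n^2-4(Q_nQ_n''-Q_n'^2).
\]
The polynomial $Q_n$ has $n(n+1)/2$ zeros, all simple. We work mainly with
\[
N:=2n+1,\qquad w_n:=\frac{t}{12}-(\log Q_n)'',\qquad b_n:=w_n+\frac t6=\frac{Q_{n+1}Q_{n-1}}{4Q_n^2}.
\]
The B\"acklund transformations of \eqref{PII} give the standard identities
\begin{equation}\label{backlund}
w_n=\frac{u_n^2+u_n'}2+\frac t{12},\qquad u_n=\frac{4b_n'-N}{8b_n},\qquad u_{n+1}=-\frac{4b_n'+N}{8b_n},
\end{equation}
and consequently
\begin{equation}\label{odes}
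w_n'''=12w_nw_n'+w_n-\frac t6,\qquad 2b_nb_n''-b_n'^2-8b_n^3+2tb_n^2+\frac{N^2}{16}=0.
\end{equation}
Buckingham and Miller \cite{BM1,BM2} use the index $m=n+1$ and the variable $x$ given by
\begin{equation}\label{x}
t=(\tfrac23)^{1/3}(m-\tfrac12)^{2/3}x.
\end{equation}
Their functions $\mathcal U_m$ and $\mathcal V_m$ are constant multiples of $Q_{n+1}/Q_n$ and $Q_{n-1}/Q_n$, while $\mathcal P_m=-(\frac23)^{1/3}u_{n+1}$ and $\mathcal Q_m=(\frac23)^{1/3}u_n$.

Clarkson and Mansfield \cite{CM} observed that the zeros of $Q_n$ form a triangular array. In \cite{BM1} it was proved that, as $m\to\infty$, they fill an open curvilinear triangle $T$ in the $x$-plane, and elliptic asymptotics were obtained on compact subsets of $T$. Bertola and Bothner \cite{BB} located the zeros in such subsets to within $o(m^{-1})$, and Bertola, Chavez-Heredia, and Grava \cite{BCG} derived quantization conditions for them by the exact WKB method. The boundary of $T$ is treated in \cite{BM2}. Theorems 1 and 2 there give trigonometric formulae with error $\bO(m^{-1})$, provided that $x$ stays away from the corners and enters $T$ by at most $\bO(m^{-1}\log m)$, which allows for a bounded number of rows of poles. Theorem 3 there gives an approximation by the tritronqu\'ee solution of Painlev\'e-I within distance $\bO(m^{-4/5})$ of a corner, away from the poles of that solution. To our knowledge the zones between these regimes have not been treated, and it was not known whether $T$ contains the zeros for every $m$.

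\subsection{Results}
Let $T_n$ be the image of $T$ under \eqref{x}. Theorem~\ref{thm:confine} in \S\ref{sec:confine} is not asymptotic:
\[
\textit{for every $n\ge1$, all zeros of $Q_n$ lie in $T_n$.}
\]
It also labels the zeros by the triples of nonnegative integers with sum $n-1$. Magnifying a corner, we recover the pole-free sector of the tritronqu\'ee solution (Corollary~\ref{cor}). That statement was conjectured in \cite{DGK} and first proved by Costin, Huang, and Tanveer \cite{CHT}, who used explicit approximate solutions.

In \S\ref{sec:uniform} we remove both restrictions on $x$ from the edge analysis of \cite{BM2}. The large parameter is
\[
\kappa\asymp 1+m\dist(x,\{\text{corners of }T\})^{5/4}.
\]
Theorem~\ref{thm:poles} locates every zero of $Q_n$ to within $\bO(\kappa^{-1})$ times the local spacing. Away from the corners this is $\bO(m^{-2})$ in the $x$-plane, from the outermost row to the center. Theorem~\ref{thm:uniform} approximates $w_n$ by a Weierstrass function plus two elementary terms, with error $\bO(\kappa^{-1})$ on all of $\overline T$, poles included. It also gives formulae for $\mathcal P_m$ and $\mathcal Q_m$. In particular, the accuracy $\bO(m^{-1})$ is retained at every depth from an edge.

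In \S\ref{sec:corner} we strengthen the corner theorem of \cite{BM2}. Theorem~\ref{thm:corner} shows that the tritronqu\'ee approximation holds through the poles, with error $\bO(m^{-2/5})$ in place of $\bO(m^{-1/5})$ on the scale of the Painlev\'e-I function. Within $\overline T$ it remains valid as long as the Painlev\'e-I variable is $o(m^{8/35})$. Our formulae determine the product and the logarithmic derivatives of $\mathcal U_m$ and $\mathcal V_m$. We do not treat their individual normalizations, nor the asymptotics exterior to $T$.

We do not use steepest descent. The description of poles by anharmonic oscillators goes back to Its and Novokshenov, and it was used to locate tritronqu\'ee poles in \cite{MD}. Labelling oscillators by coverings of the sphere is an idea of Nevanlinna, developed in \cite{EG} and applied to Painlev\'e equations in \cite{Ma,MR}. Our length-area argument is modelled on the heights theorem \cite{MaS}, and a related comparison of Schwarzian derivatives with flat metrics on compact surfaces is due to Dumas \cite{Du}. The new ingredient is an explicit quasiconformal model of the covering whose dilatation is small for every $n$. Its refinement by Airy and Hermite models parallels the choice of parametrices in \cite{BM2}.

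\subsection{Notation}
Constants implicit in $\bO$, $\lesssim$, and $\asymp$ do not depend on $n$ or on the label of a zero, except in expansions at $z=\infty$. They may depend on the fixed parameters $R$ and $c$ in the theorems. Indices $j=1,2,3$ are cyclic. The Schwarzian derivative is $\{f,z\}$, and the chordal distance on the Riemann sphere is
\[
[v,w]:=|v-w|(1+|v|^2)^{-1/2}(1+|w|^2)^{-1/2}.
\]
We set $p:=N^{1/3}/2$. The corner of $T_n$ on the negative real axis is $t_c:=-6p^2$.

\section{Flat surfaces, edges, and corners}
\subsection{Definition of the quartics $V_\nu$}
We consider polynomials
\begin{equation}\label{quartic}
V(z)=z^4+az^2+Nz+\Lambda,\qquad\text{with invariants}\quad g_2=\Lambda+\frac{a^2}{12},\quad g_3=\frac{a\Lambda}6-\frac{a^3}{216}-\frac{N^2}{16}.
\end{equation}
Let $\nu=(\nu_1,\nu_2,\nu_3)$ satisfy $\Re\nu_j>0$ and $\nu_1+\nu_2+\nu_3=N/2$. Take three strips $S_j=\{0\le\Im\zeta\le2\pi\Re\nu_j\}$. Glue the negative half of the lower side of $S_j$ to the positive half of the lower side of $S_{j+1}$ by $\zeta\mapsto-\zeta$, so that the three origins become one point $e_0$. The point $e_j:=2\pi i\nu_j$ divides the upper side of $S_j$ into two rays. Attach a half-plane along each of them, and glue these two half-planes to each other along a third ray, the \emph{free ray} of $e_j$. We obtain a flat surface $\Sigma(\nu)$ with four vertices $e_0,\dots,e_3$, each of cone angle $3\pi$ and each emitting three horizontal rays. The \emph{$j$th link} is the segment $[e_0,e_j]\subset S_j$.

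It is classical \cite{HM,St} that $\Sigma(\nu)$ is conformally a plane, in which $d\zeta^2=4V_\nu(z)\,dz^2$ for a monic quartic without cubic term whose zeros are the $e_i$. We fix $z$ by requiring the free ray of $e_3$ to tend to $-\infty$. Then $V_\nu$ is unique and continuous in $\nu$. This remains true on the closed simplex
\[
\Delta:=\{\nu_j\ge0,\ \nu_1+\nu_2+\nu_3=N/2\}
\]
if strips of width zero are allowed. At the center of $\Delta$ we have $V_\nu=z^4+Nz$. By continuity and the residue theorem, $V_\nu$ always has the form \eqref{quartic}. We call its coefficients $\hat a(\nu)$ and $\hat\Lambda(\nu)$. Thus $V_\nu$ is the solution of
\begin{equation}\label{BS}
\int_{e_0}^{e_j}\sqrt{V_\nu(z)}\,dz=\pm i\pi\nu_j,\qquad j=1,2,3,
\end{equation}
obtained by continuation from $z^4+Nz$. Let $\omega_j:=2\int_{e_0}^{e_j}V_\nu^{-1/2}dz$. Differentiating \eqref{BS} and using Legendre's relation shows that $\hat a$ and $\hat\Lambda$ are holomorphic in $(\nu_1,\nu_2)$, and that, for suitable signs of the $\omega_j$,
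\begin{equation}\label{da}
d\hat a=\omega_1\,d\nu_2-\omega_2\,d\nu_1.
\end{equation}
Rotation by $2\pi/3$ and complex conjugation realize all permutations of the indices. It is therefore enough to prove estimates for one ordering of the $|\nu_j|$.

\subsection{Size of the period lattice}
The numbers $\omega_1,\omega_2$ generate the period lattice of $\wp(\cdot\,;g_2,g_3)$. Write this lattice as $\ell\,(2\pi i\mathbb Z+\mathbb Z\log q)$, where $2\pi i\ell$ is a shortest period and $|q|<1$.

\begin{lemma}\label{lem:size}
Suppose that $|\arg\nu_j|\le\pi/4$ and $|\nu_1|\lesssim|\nu_2|\lesssim|\nu_3|$. Put $D:=N^{1/3}$ and $\delta:=|\nu_2|^{2/5}N^{-1/15}$, so that $D\delta^5=|\nu_2|^2$. Then
\begin{gather}
|e_1-e_0|\asymp\delta|\nu_1/\nu_2|^{1/2},\quad|e_2-e_0|\asymp\delta,\quad|e_3-e_0|\asymp D,\quad|e_0-p|\lesssim\delta,\quad|\hat a-t_c|\lesssim\delta^2,\label{roots}\\
|\ell|\asymp(D\delta)^{-1/2},\quad|q|\asymp|\nu_1/\nu_2|,\quad|\omega_1|\asymp|\ell|,\quad|\omega_2|\lesssim|\ell|\log(1/|q|).\label{periods}
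\end{gather}
The flat distance on $\Sigma(\nu)$ satisfies
\begin{equation}\label{flat}
|\nu_2|+\dist(e_0,z)\asymp(\delta+|z-e_0|)^{5/2}(D+|z-e_0|)^{1/2}.
\end{equation}
\end{lemma}
The proof is in \S\ref{app:size}.

\subsection{Characterization of $\partial T$ in terms of $\nu$}
For $\nu\in\Delta$ the vertical trajectories issuing from the vertices form a tree $\Gamma$, which consists of the links and six rays. Its complement consists of six \emph{faces}, one around each direction $\arg z\in\frac\pi3\mathbb Z$. On each face we use a flat coordinate $\zeta=\alpha+i\beta$ that identifies it with the half-plane $\alpha>0$.

\begin{lemma}\label{lem:boundary}
The function $\hat a$ maps $\partial\Delta$ bijectively onto $\partial T_n$.
\end{lemma}
The proof is in \S\ref{app:boundary}.

\section{Confinement of the poles to the elliptic region $T$}\label{sec:confine}
\subsection{The quartic oscillator}
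We use the following known facts. For each $(a,\Lambda)$ there is exactly one solution of \eqref{PII} with
\begin{equation}\label{laurent-u}
u(a+s)=-\frac1s+\frac a6s+\frac{1-n}4s^2+\frac1{10}\Big(\Lambda-\frac{7a^2}{36}\Big)s^3+\cdots.
\end{equation}
Its Stokes multipliers for the Jimbo-Miwa Lax pair are those of $y''=V(z)y$, with $V$ as in \eqref{quartic} \cite[\S2]{BCG}. The multipliers $s_i$, taken modulo $s_i\mapsto c^{(-1)^i}s_i$, determine the solution \cite{FIKN}. For the rational solution they all equal $\sqrt{-1}$ \cite[\S2.2]{MS}.

The solutions $y_i$ that are subdominant in the successive directions $\arg z\in\frac\pi3\mathbb Z$ satisfy $y_{i+1}=y_{i-1}+s_iy_i$. Hence $y_{i+3}$ is proportional to $y_i$ exactly when $s_{i+1}s_{i+2}=-1$. A ratio $f=y/\tilde y$ of independent solutions has the limit $c$ in one of these directions exactly when $y-c\tilde y$ is subdominant there. We obtain the following criterion.

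\begin{proposition}\label{prop}
Suppose that $-\frac12\{f,z\}=V$ has the form \eqref{quartic}, and that $f$ has equal limits in each of the three pairs of opposite directions $\arg z\in\frac\pi3\mathbb Z$. Then $Q_n(a)=0$, the function $u_n$ has the expansion \eqref{laurent-u}, and
\begin{equation}\label{laurent-w}
w_n(a+s)=\frac1{s^2}+\frac s{12}+\frac{g_2}{20}s^2+\frac a{36}s^3+\frac1{28}\Big(g_3+\frac9{16}\Big)s^4+\cdots.
\end{equation}
\end{proposition}
The first three terms of \eqref{laurent-w} come from \eqref{backlund}. The next two come from the constant terms of the two equations \eqref{odes}.

\subsection{A quasiconformal parametrix}
A \emph{label} is a triple $\kk$ of nonnegative integers with $k_1+k_2+k_3=n-1$. Given $\kk$, put $\nu_j:=k_j+\frac12$. We construct an approximation $\dot f$ to $f$ on $\Sigma(\nu)$.

For $\alpha\ge0$ let $\vartheta:=\arg(e^\alpha+e^{i\pi/3})\in(0,\pi/6]$ and $\varphi(\alpha):=-\log\tan(3\vartheta/2)$. Using $e^\alpha=\sin(\frac\pi3-\vartheta)/\sin\vartheta$ and $\sin3\vartheta=4\sin\vartheta\sin(\frac\pi3-\vartheta)\sin(\frac\pi3+\vartheta)$, we find
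\begin{equation}\label{phi}
\varphi(0)=0,\qquad\varphi'(\alpha)=\frac{\sin\frac\pi3}{\sin(\frac\pi3+\vartheta)}\in\Big[\frac{\sqrt3}2,1\Big),\qquad\int_0^\infty(1-\varphi')\,d\alpha=\log\frac{3\sqrt3}4.
\end{equation}
On the cone $\arg\zeta\in\mathbb R/3\pi\mathbb Z$, define $\dot f_0$ first for $\zeta=\alpha+i\beta$ with $|\arg\zeta|\le\pi/2$ by
\[
\dot f_0=ie^\zeta\ \ (\beta\ge\tfrac\pi2),\qquad
\frac{\dot f_0-e^{i\pi/3}}{\dot f_0-e^{-i\pi/3}}=\Big(\tanh\frac{\varphi(\alpha)+i\beta}2\Big)^{2/3}\ \ (|\beta|\le\tfrac\pi2),\qquad
\dot f_0=1+ie^\zeta\ \ (\beta\le-\tfrac\pi2).
\]
The choice of $\varphi$ makes these formulae agree for $\beta=\pm\pi/2$. Extend $\dot f_0$ by $\dot f_0(e^{i\pi}\zeta)=\mathsf R(\dot f_0(\zeta))$, where $\mathsf R(v):=1/(1-v)$ is the rotation of order three about $e^{i\pi/3}$. The boundary values on $\arg\zeta=\pi/2$ match, and $\dot f_0$ is a local homeomorphism of the cone to the sphere. Its limits along the three horizontal rays are $\infty$, $0$, and $1$.

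On the lower half of $S_j$ put $\dot f:=\mathsf R^{j-1}(\dot f_0(\zeta))$. On the upper half of $S_j$ and on the two attached half-planes put $\dot f:=\mathsf R^{j-1}(1/\dot f_0(2\pi i\nu_j-\zeta))$. In both formulae $S_j$ is placed in the sector $0\le\arg\le\pi$ of the cone. They agree on the middle line of $S_j$, because $2\pi\nu_j\ge\pi$ and $e^{2\pi i\nu_j}=-1$. The resulting local homeomorphism has three properties.

First, its limit along the free ray of $e_j$ is $\mathsf R^{j-1}(1)$. This is also its limit in the opposite direction, along the ray separating $S_{j+1}$ from $S_{j+2}$.

Second, $\dot f$ is a M\"obius image of $e^\zeta$ outside the twelve \emph{arms}, by which we mean the half-strips of width $\pi$ centered on the horizontal rays. In each face there is a M\"obius map $\mathsf M$ with
\begin{equation}\label{face}
\log(\mathsf M\dot f)=\zeta+\text{const}+\bO(e^{-\alpha}),\qquad\alpha\to\infty,
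\end{equation}
together with first derivatives, uniformly in $\beta$ and $\kk$. This holds because $\dot f_0=ie^\zeta(1+\bO(e^{-\alpha}))$ in all three formulae above.

Third, the complex dilatation $\mu$ of $\dot f$ is supported on the arms, where $|\mu|=(1-\varphi')/(1+\varphi')=\bO(e^{-\alpha})$. By \eqref{phi},
\begin{equation}\label{mu}
\|\mu\|_\infty\le7-4\sqrt3<0.072,\qquad\int_{\Sigma(\nu)}|\mu|^2d\alpha\,d\beta\le12\pi\cdot0.072\cdot\frac{\log(3\sqrt3/4)}{1+\sqrt3/2}<0.4.
\end{equation}

\subsection{Correction of the parametrix}
Let $\mu$ be any Beltrami coefficient in the $z$-plane with $\|\mu\|_\infty<1$ and $\mu=\bO(e^{-|z|})$. Its principal solution \cite{AIM} is the quasiconformal homeomorphism
\begin{equation}\label{principal}
F(z)=z+\frac1\pi\int\frac{h(\xi)}{z-\xi}\,d^2\xi,\qquad h=\bar\partial F=\mu(1+\mathcal Bh),
\end{equation}
where the Beurling transform $\mathcal B$ is an isometry of $L^2$. Since $e^{|\xi|/2}h\in L^{2+\epsilon}$ for some $\epsilon>0$, we have $F(z)=z+c_1z^{-1}+c_2z^{-2}+c_3z^{-3}+\bO(z^{-4})$ with $c_i=\pi^{-1}\int\xi^{i-1}h\,d^2\xi$. For two quartics $V$ and $V_0$ of the form \eqref{quartic}, it follows that
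\begin{multline}\label{compare}
\int^{F(z)}\sqrt V-\int^z\sqrt{V_0}=\Big(c_1+\frac{a-a_0}2\Big)z+\text{const}\\
+\Big(c_3+c_1^2+\frac{ac_1}2+\frac{a^2-a_0^2}8-\frac{\Lambda-\Lambda_0}2\Big)\frac1z+\bO(z^{-2}).
\end{multline}

\begin{lemma}\label{lem:straighten}
Let $V_0$ have the form \eqref{quartic}. Let $\dot f$ be a quasiregular local homeomorphism of $\C$ to the sphere with dilatation $\mu=\bO(e^{-|z|})$. Suppose that all directions are covered by open sectors in each of which $\log(\mathsf M\dot f)-2\int^z\sqrt{V_0}$ is bounded near $\infty$ for some M\"obius map $\mathsf M$, and that in one sector this difference is constant. Then $f:=\dot f\circ F^{-1}$ is meromorphic, and $V:=-\frac12\{f,z\}$ is given by
\begin{equation}\label{correction}
V(z)=V_0(z)+\frac2\pi\int(\xi^2-z^2)h(\xi)\,d^2\xi+c_1^2.
\end{equation}
\end{lemma}
\begin{proof}
The function $f$ is meromorphic and locally univalent, so $V$ is entire. In slightly smaller sectors $\mathcal L:=\log(\mathsf Mf)\sim\pm\frac23z^3$, so Cauchy's estimates give $V=\frac14\mathcal L'^2-\frac12\{\mathcal L,z\}=\frac14\mathcal L'^2+\bO(z^{-2})$. Hence $V$ is a monic quartic. In the distinguished sector the left side of \eqref{compare} is $\text{const}+\bO(z^{-3})$. The absence of terms in $z^2$ and $\log z$ shows that $V$ has the form \eqref{quartic}. Then \eqref{compare} gives $a-a_0=-2c_1$ and $\Lambda-\Lambda_0=2c_3+c_1^2$.
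\end{proof}

The lemma applies to the parametrix of a label $\kk$, with $V_0=V_\nu$ and with sectors lying in the six faces and the six attached half-planes. We call the resulting objects $f_\kk$ and $V_\kk=z^4+a_\kk z^2+Nz+\Lambda_\kk$. By Proposition~\ref{prop}, $Q_n(a_\kk)=0$.

\subsection{A length-area inequality}
The next lemma says that collapsing a link requires a definite amount of dilatation.

\begin{lemma}\label{lem:energy}
Let $\nu$ be an interior point of $\Delta$ with smallest coordinate $\nu_{\min}$, and let $\nu'\in\partial\Delta$. Let $F$ be as in \eqref{principal}, with $\|\mu\|_\infty<1/\sqrt2$. If $\hat a(\nu')=\hat a(\nu)-2c_1$, then
\begin{equation}\label{energy}
4\pi\nu_{\min}^2\log(1+2\pi)\le\frac4{(1-\sqrt2\|\mu\|_\infty)^2}\int_{\Sigma(\nu)}|\mu|^2d\alpha\,d\beta.
\end{equation}
\end{lemma}
\begin{proof}
Regard $F$ as a map from $\Sigma(\nu)$ to $\Sigma(\nu')$, and mark objects on the second surface with primes. Gradients and areas refer to the flat metrics. Each face $\Pi$ corresponds to the face $\Pi'$ lying in the same direction. Off the null set $F^{-1}(\Gamma')$, write $\zeta'\circ F=A+iB$, and let $J$ be the Jacobian. The function $A=\dist(F(\cdot),\Gamma')$ is continuous on the whole surface.

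For each face $\Pi$ choose a continuous function $\chi_\Pi$ on $\Gamma'$ that has slope $\pm1$ on every link and ray and equals $\beta'+\text{const}$ on $\partial\Pi'$. Extend it to $\Sigma(\nu')$ so that it is constant on horizontal half-lines. Set $\tilde B:=\chi_\Pi\circ F$ on $\Pi$, so that $|\nabla\tilde B|=|\nabla B|$. Define $\mathcal E\ge0$ by
\[
\mathcal E^2:=(|\nabla A|-1)^2+|\nabla(\tilde B-\beta)|^2.
\]
We show that $\int\mathcal E^2$ lies between the two sides of \eqref{energy}.

\emph{Upper bound.} Since $4|\bar\partial(A+iB)|^2=|\nabla A|^2+|\nabla B|^2-2J$, we have
\begin{equation}\label{pointwise}
4|\bar\partial(A+iB)|^2-\mathcal E^2=2\big(|\nabla A|+\tilde B_\beta-1-J\big).
\end{equation}
Let $\Omega_R$ be the set of points with $\alpha<R$ whose horizontal projection onto $\Gamma$ is within distance $R$ of $e_0$. Near $\infty$ introduce the signed coordinates
\[
\alpha_*+i\beta_*:=2\int^z\sqrt{V_\nu},\qquad A_*+iB_*:=2\int^{F(z)}\sqrt{V_{\nu'}},
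\]
where both roots are asymptotic to $z^2$, $|\alpha_*|=\alpha$, and $|A_*|=A$. By \eqref{compare}, their difference $\psi$ is single-valued and equals $\text{const}+\bO(1/z)$. Thus $F$ maps the far part of $\Pi$ into a bounded neighborhood of $\Pi'$, and on that far part $\alpha\,d\tilde B=\alpha_*\,dB_*$. Apply Stokes' theorem face by face, using $\alpha=0$ on $\Gamma$ and $\alpha'=0$ on $\Gamma'$. For almost every large $R$ we get
\[
\int_{\Omega_R}1=\oint\alpha_*\,d\beta_*,\qquad\int_{\Omega_R}J=\oint A_*\,dB_*,\qquad\int_{\Omega_R}\tilde B_\beta=\oint\alpha_*\,dB_*,
\]
with line integrals over $\partial\Omega_R$. Next, $\Omega_R$ is swept out by horizontal segments of length $2R$. The two ends of such a segment are mapped into different faces, so $A$ vanishes somewhere on it. The variation of $A$ along the segment is therefore at least the sum of its two end values. This gives $\int_{\Omega_R}|\nabla A|\ge\oint A_*\,d\beta_*$. Altogether,
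\[
\int_{\Omega_R}\big(|\nabla A|+\tilde B_\beta-1-J\big)\ge-\oint\Re\psi\,d\Im\psi.
\]
Near $\infty$ we have $\bar\partial\psi\in L^2$, so Caccioppoli's inequality gives $\nabla\psi\in L^2$. As $\partial\Omega_R$ has length $\bO(R)$, it follows that $\int^\infty(\oint|d\psi|)^2dR/R<\infty$. Hence the last line integral tends to zero along a sequence $R\to\infty$. Finally,
\[
|\bar\partial(A+iB)|=|\mu|\,|\partial(A+iB)|\le|\mu|\Big(\frac{|\nabla A|^2+|\nabla B|^2}2\Big)^{1/2}\le|\mu|\Big(1+\frac{\mathcal E}{\sqrt2}\Big).
\]
So \eqref{pointwise} yields $\|\mathcal E\|\le2\|\mu\|+\sqrt2\|\mu\|_\infty\|\mathcal E\|+o(1)$ in $L^2(\Omega_R)$ along that sequence. This is the upper bound.

\emph{Lower bound.} Let $\nu_j'=0$, so that the $j$th link of $\Gamma$ corresponds to a single point $o$ of $\Gamma'$. Removing this link from $\Gamma$ leaves four branches. On the corresponding four branches of $\Gamma'$ put $\chi:=\pm\dist(o,\cdot)$, with signs alternating in cyclic order. For each of the four faces $\Pi$ touching the link, the line $\partial\Pi'$ passes through $o$ from one branch to the next. We may therefore choose $\chi_\Pi=\epsilon_\Pi\chi$, where the signs $\epsilon_\Pi$ alternate.

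For $0<r<2\pi\nu_{\min}$ the points at distance $r$ from the link form a closed curve $C_r$ of length $4\pi(\nu_j+r)$ that runs through these four faces. On the one hand, $\oint_{C_r}\epsilon_\Pi\,d\tilde B=\oint_{C_r}d(\chi\circ F)=0$ for almost every $r$. On the other hand, the increments of $\beta$ in the four faces are alternately $2\pi\nu_j+2r$ and $2r$, so $\oint_{C_r}\epsilon_\Pi\,d\beta=\pm4\pi\nu_j$. Hence $\int_{C_r}\mathcal E\ge4\pi\nu_j$, and by the Cauchy-Schwarz inequality
\[
\int\mathcal E^2\ge\int_0^{2\pi\nu_{\min}}\frac{4\pi\nu_j^2\,dr}{\nu_j+r}=4\pi\nu_j^2\log\Big(1+\frac{2\pi\nu_{\min}}{\nu_j}\Big)\ge4\pi\nu_{\min}^2\log(1+2\pi).\qedhere
\]
\end{proof}

\begin{theorem}[Confinement for every degree]\label{thm:confine}
For every $n\ge1$, the map $\kk\mapsto a_\kk$ is a bijection from the labels onto the zeros of $Q_n$, and all of these zeros lie in the open region $T_n$. In particular, for every $m\ge1$ all poles of $\mathcal U_m$ and $\mathcal V_m$, viewed in the $x$-plane, lie in $T$.
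\end{theorem}
\begin{proof}
By \eqref{laurent-u}, $a_\kk$ determines $\Lambda_\kk$. It therefore determines $f_\kk$, whose three limits are prescribed. The set $f_\kk^{-1}(\mathbb R\cup\{\infty\})$ is the image under $F$ of a family of disjoint horizontal lines. Exactly $2k_j+1$ of them join the two directions at infinity that are joined by $S_j$. Thus $a_\kk$ determines $\kk$. Since there are $n(n+1)/2$ labels, the map is a bijection.

Lemma~\ref{lem:energy} with $\mu=0$, together with Lemma~\ref{lem:boundary}, shows that $\hat a(\nu)\notin\partial T_n$ for interior points $\nu$ of $\Delta$. The center of $\Delta$ is mapped to $0\in T_n$, so
\begin{equation}\label{inside}
\hat a(\operatorname{int}\Delta)\subset T_n.
\end{equation}
Now fix $\kk$. For $0\le\theta\le1$ let $c_1(\theta)$ be the coefficient $c_1$ of the principal solution for $\theta\mu$. The path $\hat a(\nu)-2c_1(\theta)$ is continuous, starts in $T_n$, and ends at $a_\kk$. If it met $\partial T_n$, then \eqref{energy} would hold for some $\theta\mu$. But the left side of \eqref{energy} is at least $\pi\log(1+2\pi)>6$, while by \eqref{mu} the right side is less than $2$.
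\end{proof}

\section{Uniform analysis on the closed region $\overline T$}\label{sec:uniform}
Let $\kk$ be a label, let $\nu_j=k_j+\frac12$, and let $\kappa$ be the second largest of $\nu_1,\nu_2,\nu_3$. Choose $j$ with $k_j$ smallest, and define $\nu^*$ by
\begin{equation}\label{nustar}
\nu_j^*:=\nu_j,\qquad\nu^*_{j\pm1}:=\nu_{j\pm1}\pm\frac\sigma{2\pi i},\qquad\sigma:=\log\frac{k_j!\,e^{\nu_j}}{\sqrt{2\pi}\,\nu_j^{\nu_j}}.
\end{equation}
Stirling's formula gives $|\sigma|\le1/(24\nu_j)\le1/12$. From now on $a^*$, $g_2^*$, $g_3^*$, $\ell$, and $q$ refer to $V_{\nu^*}$. By Lemma~\ref{lem:size},
\[
|\ell|\asymp N^{-2/15}\kappa^{-1/5}\qquad\text{and}\qquad|q|\gtrsim\kappa^{-1}.
\]
In the proofs we assume that $j=1$ and $\nu_1\le\nu_2=\kappa\le\nu_3$.

\subsection{The inner (Airy and Hermite) parametrices}
We use two model surfaces, each with flat structure $4V_0(\xi)\,d\xi^2$. The first is the cone, with $V_0=\xi$, and its \emph{core} is the vertex. The second consists of $S_1$ with two half-planes attached on each side. It has $V_0=\xi^2-2\nu_1$, and its core is the link. On it we use the branch $\zeta=2\int_{\sqrt{2\nu_1}}^\xi\sqrt{V_0}\sim\xi^2$ outside the core. On both surfaces $\dot f$ is defined as before. Let $G$ be the principal solution for its dilatation in the $\xi$-plane.

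\begin{lemma}\label{lem:inner}
There is an absolute constant $\rho_0$ such that, at flat distance $\rho\ge\rho_0$ from the core,
\[
\zeta\circ G-\zeta=\begin{cases}\bO(\rho^{-1})&\text{in the first model},\\-\sigma+\bO(\rho^{-1})&\text{in the second model},\end{cases}\qquad\nabla(\zeta\circ G-\zeta)=\bO(\rho^{-2}),
\]
uniformly in $k_1$.
\end{lemma}
\begin{proof}
We have $G=\xi+c_1/\xi+\cdots$. The argument of Lemma~\ref{lem:straighten} shows that $f=\dot f\circ G^{-1}$ satisfies $-\frac12\{f,\xi\}=V_0$, since in these degrees no coefficient is free to change. In the first model $\zeta\circ G-\zeta\to0$ at infinity. In the second the limit is $2c_1$, which is real by reflection symmetry.

To compute it, normalize $\dot f$ to have the limits $\infty,0,1$ in the directions $1,i,-i$. Then $\dot f=ie^\zeta$ for large $\xi$ on the ray $\arg\xi=\pi/4$. The ratio of solutions with these limits is given in terms of the Hermite polynomial by
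\[
f(\xi)=\frac{e^{\xi^2}}{2\pi iH_{k_1}(\xi)}\int_{\mathbb R}\frac{H_{k_1}(s)e^{-s^2}}{s-\xi}\,ds\quad(\Im\xi>0),\qquad|f(\xi)|\sim\frac{k_1!}{2^{k_1+1}\sqrt\pi}\big|\xi^{-2\nu_1}e^{\xi^2}\big|.
\]
Since $\zeta=\xi^2-2\nu_1\log\xi-\nu_1-\nu_1\log(2/\nu_1)+o(1)$, we get $\log|f|=\Re\zeta+\sigma+o(1)$. Thus $\dot f=f\circ G$ forces $2c_1=-\sigma$.

Now consider the flat disk of radius $\rho/4$ about a point at distance $\rho$ from the core. If it meets an arm, then $\alpha\ge\rho/4-2$ throughout the disk. By \eqref{face}, in all cases some function $\mathcal L=\log(\mathsf M\dot f)$ equals $\zeta+\text{const}+\bO(e^{-\rho/4})$ on the disk, together with first derivatives. The map $Z:=G\circ\mathcal L^{-1}$ is holomorphic and univalent on a disk of radius $\rho/5$. By the Kraus-Nehari bound, its Schwarzian derivative at the center is $\bO(\rho^{-2})$. Since $\mathsf Mf\circ Z=\exp$, the chain rule gives
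\[
4V_0(Z)Z'^2=1+2\{Z,\mathcal L\}=1+\bO(\rho^{-2}).
\]
This is the gradient estimate, the sign being fixed by continuation from infinity. Integrating it along the geodesic ray that leads straight away from the core gives the other estimate.
\end{proof}

\subsection{The global parametrix and the location of the poles}
Outside a small neighborhood of the first link, the translation $\zeta\mapsto\zeta-\sigma$ of the second model extends to an isometry of $\Sigma(\nu)$ into $\Sigma(\nu^*)$. Indeed, in strip coordinates it translates $S_2$ by $\sigma$ and $S_3$ by $-\sigma$, in agreement with \eqref{nustar}.

Regard the first link, $e_2$, and $e_3$ as cores, with radii $\rho=\nu_2$, $\nu_2$, and $\nu_3$ respectively. Their $2\rho$-neighborhoods are disjoint. Define $\Phi:\Sigma(\nu)\to\Sigma(\nu^*)$ to be $G$ within distance $\rho$ of each core, and to be the isometry outside the $2\rho$-neighborhoods. In each collar, interpolate the two flat displacements linearly in the distance. If $\rho<\rho_0$, use the identity in place of $G$. In a collar the differential of $\Phi$ differs from the identity by $\bO(\rho^{-2})$, and by at most $|\sigma|/\rho\le1/6$ when $\rho<\rho_0$. Increasing $\rho_0$ if necessary, we see that $\Phi$ is a proper local homeomorphism, hence a homeomorphism.

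Let $\mu^*$ be the dilatation of $\dot f^*:=\dot f\circ\Phi^{-1}$. It vanishes where $G$ is used. It is $\bO(\rho^{-2})$ in the collars and $\bO(e^{-\alpha})$ on the remaining parts of the arms. Hence, by \eqref{flat}, with $r:=|z-e_0|$,
\begin{equation}\label{mustar}
|\mu^*|\le\tfrac12,\qquad|\mu^*(z)|\lesssim(\kappa+\dist(e_0,z))^{-2}\asymp(\delta+r)^{-5}(D+r)^{-1}.
\end{equation}
Near infinity $\Phi$ is a flat translation, so $\Phi(z)=z+\bO(1/z)$. Therefore $F^*:=F\circ\Phi^{-1}$ is the principal solution for $\mu^*$, and $\dot f^*=f_\kk\circ F^*$. In the variable $(z-e_0)/\delta$, the estimate \eqref{mustar} bounds $\bar\partial F^*$ in $L^1\cap L^{2+\epsilon}$ uniformly, so
\begin{equation}\label{displace}
|F^*(z)-z|\lesssim\delta.
\end{equation}

\begin{theorem}[Uniform location of the poles]\label{thm:poles}
For all $n\ge1$ and all labels $\kk$,
\[
|a_\kk-a^*|\lesssim|\ell|\kappa^{-1}\asymp N^{-2/15}\kappa^{-6/5}.
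\]
Moreover, the invariants of $V_\kk$ satisfy $\ell^4(g_2-g_2^*)=\bO(\kappa^{-2})$ and $\ell^6(g_3-g_3^*)=\bO(\kappa^{-2})$.
\end{theorem}
\begin{proof}
Apply \eqref{correction} to $\dot f^*$, with $V_0=V_{\nu^*}$ and $h=\bar\partial F^*$. Norms now refer to area in the $z$-plane. By \eqref{principal}, $\|h\|_2\le2\|\mu^*\|_2$, and so for any weight $\varpi$,
\[
\|\varpi h\|_1\le\|\varpi\mu^*\|_1+2\|\varpi\mu^*\|_2\|\mu^*\|_2.
\]
From \eqref{mustar} we get $\|\mu^*\|_1\lesssim D^{-1}\delta^{-3}$ and $\|\mu^*\|_2\lesssim D^{-1}\delta^{-4}$. For $\varpi=|z^2-e_0^2|\lesssim r(D+r)$ we get $\|\varpi\mu^*\|_1\lesssim\delta^{-2}$ and $\|\varpi\mu^*\|_2\lesssim\delta^{-3}$. Since $D\delta^5\asymp\kappa^2\ge\frac14$ and $\delta\lesssim D$, we conclude that
\[
|a_\kk-a^*|=2|c_1|\lesssim D^{-1}\delta^{-3}\asymp|\ell|\kappa^{-1},\qquad|V_\kk(e_0)|\lesssim\delta^{-2}\asymp D\delta^3\kappa^{-2}.
\]
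By \eqref{roots}, the Taylor coefficients $v_i$ of $V_{\nu^*}$ at $e_0$ are $\bO(D\delta^{3-i})$. By what was just proved, those of $V_\kk$ differ from them by $\bO(D\delta^{3-i}\kappa^{-2})$. Now $g_2$ is a combination of products $v_iv_j$ with $i+j=4$, and $g_3$ is a combination of products $v_iv_jv_l$ with $i+j+l=6$. The remaining claims follow from $|\ell|^{-2}\asymp D\delta$.
\end{proof}

\subsection{Asymptotic formulae for the rational Painlev\'e-II functions}
To each label we attach the rectangle
\[
\mathcal R_\kk(R):=\big\{a^*+\ell s:\ |\Im s|\le R,\ |\Re s|\le\tfrac12\log(1/|q|)+R\big\}.
\]
\begin{lemma}\label{lem:cover}
There is an absolute constant $R_0$ such that, for every $n\ge1$, the rectangles $\mathcal R_\kk(R_0)$ cover $\overline{T_n}$. For $t\in\mathcal R_\kk(R)$ we have $\kappa\asymp1+m\dist(x,\{\text{corners of }T\})^{5/4}$.
\end{lemma}
The proof is in \S\ref{app:cover}.

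\begin{theorem}[Asymptotics on the closed elliptic region]\label{thm:uniform}
Define
\[
\dot w_\kk(t):=\wp(t-a^*;g_2^*,g_3^*)+\frac{2a^*\ell^2-1}{12}\,(t-a^*)+\frac{2a^*\ell^2+1}{24}\,\ell\sinh\frac{t-a^*}\ell.
\]
For each fixed $R$, uniformly for all $n\ge1$, all labels $\kk$, and all $t\in\mathcal R_\kk(R)$,
\begin{equation}\label{main}
\big[\ell^2w_n(t),\,\ell^2\dot w_\kk(t)\big]=\bO(\kappa^{-1}).
\end{equation}
Let $\dot b:=\dot w_\kk+t/6$ and fix $c>0$. At the points of $\mathcal R_\kk(R)$ where $|\ell^2\dot w_\kk|\le1/c$ and $|\dot b|\ge cN^{2/3}$, we have for large $\kappa$
\begin{equation}\label{main-u}
u_n=\frac{4\dot b'-N}{8\dot b}+\bO(N^{-1/15}\kappa^{-3/5}),\qquad u_{n+1}=-\frac{4\dot b'+N}{8\dot b}+\bO(N^{-1/15}\kappa^{-3/5}).
\end{equation}
Away from the corners, \eqref{main-u} gives $m^{-1/3}\mathcal Q_m$ and $m^{-1/3}\mathcal P_m$ with error $\bO(m^{-1})$.
\end{theorem}
\begin{proof}
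The chordal distance is bounded, so we may assume that $\kappa$ is large. Put $W(s):=\ell^2w_n(a_\kk+\ell s)$ and $P(s):=\ell^2\wp(\ell s;g_2^*,g_3^*)$. By \eqref{odes},
\begin{equation}\label{W}
W'''=12WW'+\varepsilon_1W+\varepsilon_2-\tfrac16\varepsilon_1^2s,\qquad\varepsilon_1:=\ell^3,\quad\varepsilon_2:=-\tfrac16a_\kk\ell^5.
\end{equation}
Both $\varepsilon_1$ and $\varepsilon_2$ are $\bO(\kappa^{-1})$ by Lemma~\ref{lem:size}. We will show that $W$ is within chordal distance $\bO(\kappa^{-1})$ of
\begin{equation}\label{Wdot}
P(s)-\Big(\varepsilon_2+\frac{\varepsilon_1}{12}\Big)s-\frac12\Big(\varepsilon_2-\frac{\varepsilon_1}{12}\Big)\sinh s.
\end{equation}
This function has bounded spherical derivative on the rectangle. So Theorem~\ref{thm:poles} allows us to replace $a_\kk$ by $a^*$, and \eqref{main} follows.

\emph{Bounded $s$.} The Laurent series of $W$ at $0$ is determined by $\varepsilon_1$, $\varepsilon_2$, and its coefficients of $s^2$ and $s^4$. By the usual majorant argument, it converges in a fixed punctured disk and is analytic in these four bounded parameters. By \eqref{laurent-w} and Theorem~\ref{thm:poles}, the last two parameters differ from those of $P$ by $\bO(\kappa^{-2})$. The poles of $P$ are at least $2\pi$ apart. Continuation by \eqref{W} therefore gives $W=P+\bO(\kappa^{-1})$ on bounded sets, outside the disks of radius $\frac12$ about these poles.

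Let $s_1$ be the center of such a disk. Every principal part of $W$ has the form $(s-s')^{-2}$. Integrating $(s-s_1)W$ and $(s-s_1)^2W$ over $|s-s_1|=1$ shows that $W$ has exactly one pole in the disk, located at $s_1+\bO(\kappa^{-1})$. By the maximum principle the regular parts of $W$ and $P$ differ by $\bO(\kappa^{-1})$ there. Thus $[W,P]=\bO(\kappa^{-1})$ for bounded $s$, where the other terms of \eqref{Wdot} are negligible.

\emph{Large $s$.} It remains to treat small $|q|$ and $1\le X:=\Re s\le\frac12\log(1/|q|)+R$; the case $\Re s\le-1$ is symmetric. Let $\phi:=(2\sinh\frac s2)^{-2}$ and $P_0:=\frac1{12}+\phi$. The Fourier expansion of $\wp$ gives $P-P_0=\bO(|q|e^X)$, and likewise for the derivative.

Let $W_1$ be the term of first order in $(\varepsilon_1,\varepsilon_2)$ of the above Laurent family at $P_0$. It is regular at $0$ and solves $W_1'''=12(P_0W_1)'+\varepsilon_1P_0+\varepsilon_2$. Its coefficients of $s^2$ and $s^4$ vanish, so it is odd. With $\gamma:=\frac12\coth\frac s2$, one integration gives
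\[
W_1''-(1+12\phi)W_1=(\varepsilon_2+\tfrac1{12}\varepsilon_1)s-\varepsilon_1\gamma.
\]
Since $\phi=\bO(e^{-X})$, variation of constants shows that
\[
W_1=C\sinh s-(\varepsilon_2+\tfrac1{12}\varepsilon_1)s+\bO(\kappa^{-1})
\]
for some constant $C$. To find $C$, multiply the equation by $\phi'$ and take the odd antiderivative, using $\phi''=\phi+6\phi^2$ and $\gamma'=-\phi$:
\[
W_1'\phi'-W_1\phi''=(\varepsilon_2+\tfrac1{12}\varepsilon_1)(s\phi+\gamma)-\varepsilon_1\big(\gamma\phi+\tfrac16(\phi'+\gamma)\big).
\]
Letting $s\to+\infty$ gives $C=-\frac12(\varepsilon_2-\frac1{12}\varepsilon_1)$, as in \eqref{Wdot}.

Put $E:=W-P-W_1$ and $\|E\|:=|E|+|E'|+|E''|$. By analyticity in the parameters and $\kappa^{-1}\lesssim|q|$, we have $\|E\|\lesssim|q|/\kappa$ for $X=1$. Moreover,
\[
E'''=\big(12P_0E+12(P-P_0)(W_1+E)+6(W_1+E)^2\big)'+\varepsilon_1(P-P_0+W_1+E)-\tfrac16\varepsilon_1^2s.
\]
As long as $\|E\|\le|q|e^X$, this implies
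\[
|E'''-E'|\lesssim(e^{-X}+|q|e^X)\|E\|+|q|e^{2X}/\kappa.
\]
Solutions of $E'''=E'$ grow at most like $e^X$, and $e^{-X}+|q|e^X$ has bounded integral over our range. Gronwall's inequality along horizontal lines gives $\|E\|\lesssim|q|e^{2X}/\kappa$. Since $e^X\lesssim\kappa^{1/2}$, this is much smaller than $|q|e^X$, so the assumption persists. Since $|q|e^{2X}\lesssim1$, we obtain $E=\bO(\kappa^{-1})$. This proves \eqref{main}.

Under the additional conditions, \eqref{main} and Cauchy's estimate give $b_n-\dot b=\bO(|\ell|^{-2}/\kappa)$ and $b_n'-\dot b'=\bO(|\ell|^{-3}/\kappa)$, while $\dot b'=\bO(D^3)$. Substitution into \eqref{backlund} gives the error $\bO(\delta/\kappa)$, which is \eqref{main-u}.
\end{proof}

\section{Analysis near a corner of $T$}\label{sec:corner}
Set
\[
\lambda:=p^{-2/5},\qquad\eta:=\lambda^3\asymp m^{-2/5},\qquad\tau:=\frac{t-t_c}\lambda=\frac{2^{1/15}}{3^{1/3}}(m-\tfrac12)^{4/5}(x-x_c),\qquad Y_n(\tau):=\lambda^2w_n(t),
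\]
where $x_c=-(9/2)^{2/3}$. By \eqref{odes},
\begin{equation}\label{Yn}
Y_n'''=12Y_nY_n'+1+\eta Y_n-\tfrac16\eta^2\tau.
\end{equation}
Let $Y$ be the real tritronqu\'ee solution of $Y''=6Y^2+\tau$, for which $Y\sim-(-\tau/6)^{1/2}$ in $|\arg(-\tau)|<4\pi/5$. Theorem 3 of \cite{BM2} states that $u_n$ and $u_{n+1}$ both equal $p(1+\eta Y(\tau)+\bO(m^{-3/5}))$, uniformly on compact sets free of poles of $Y$. By \eqref{backlund} it follows that
\begin{equation}\label{known}
Y_n\to Y\quad\text{locally uniformly away from the poles of }Y.
\end{equation}

\begin{corollary}[The Dubrovin conjecture; first proved in \cite{CHT}]\label{cor}
The function $Y$ has no poles in the sector $|\arg(-\tau)|<4\pi/5$.
\end{corollary}
\begin{proof}
By \eqref{known} and the maximum principle, each pole of $Y$ is a limit of poles of $Y_n$. By Theorem~\ref{thm:confine} these lie in the image of $T$. The region $T$ is symmetric about the real axis and has opening angle $2\pi/5$ at $x_c$ \cite[Proposition 1]{BM2}. So every such limit lies in the closed sector $|\arg\tau|\le\pi/5$.
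\end{proof}

\subsection{Comparison of different degrees}
Let $k_3$ be the largest entry of $\kk$, and put $M:=\kappa^{2/5}$. In the coordinate $\xi:=\lambda^{-1/2}(z-p)$ we have $V_\kk\,dz^2=\tilde V\,d\xi^2$, where
\begin{equation}\label{cubic}
\tilde V=4\xi^3+2\tau_\kk\xi+H_\kk+\eta(\xi^4+\tau_\kk\xi^2),\qquad\tau_\kk:=(a_\kk-t_c)/\lambda,
\end{equation}
and $H_\kk$ is a constant. Lemma~\ref{lem:size} and the proof of Theorem~\ref{thm:poles} give $\tau_\kk=\bO(M^2)$ and $H_\kk=\bO(M^3)$.

\begin{lemma}\label{lem:corner}
Fix $k_1$ and $k_2$. As $k_3\to\infty$, the pair $(\tau_\kk,H_\kk)$ has a limit $(\tau_\infty,H_\infty)$. Whenever $\eta M$ is sufficiently small, $\tau_\kk=\tau_\infty+\bO(\eta M^3)$ and $H_\kk=H_\infty+\bO(\eta M^4)$.
\end{lemma}
\begin{proof}
Let $\kk'=(k_1,k_2,k_3')$ with $k_3'\ge k_3$, and use the appropriate coordinate $\xi$ for each of the two labels. The balls of radius $\nu_3$ about $e_0$ in the two surfaces $\Sigma(\nu^*)$ are related by an isometry $\iota$, which identifies the two maps $\dot f^*$. Hence $\psi:=F^*_{\kk'}\circ\iota\circ(F^*_\kk)^{-1}$ satisfies $f_\kk=f_{\kk'}\circ\psi$ and is conformal. By \eqref{flat} and \eqref{displace}, it is defined on a disk $|\xi|<c_0/\eta$ with $c_0$ absolute, and $\psi=\bO(M+|\xi|)$ there. So $\psi_0:=\psi(0)=\bO(M)$ and $\psi_1:=\psi'(0)=\bO(1)$. The distortion theorems for univalent functions give, for $|\xi|\lesssim M$,
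\[
\psi=\psi_0+\psi_1\xi+\bO(\eta M^2),\qquad\psi'=\psi_1+\bO(\eta M),\qquad\{\psi,\xi\}=\bO(\eta^2).
\]
The chain rule for the Schwarzian derivative now yields, on the same set,
\[
4\xi^3+2\tau_\kk\xi+H_\kk=\psi_1^2\big(4(\psi_0+\psi_1\xi)^3+2\tau_{\kk'}(\psi_0+\psi_1\xi)+H_{\kk'}\big)+\bO(\eta M^4).
\]
Comparing coefficients, we find
\[
\psi_1^5=1+\bO(\eta M),\quad\psi_0=\bO(\eta M^2),\quad\tau_\kk=\psi_1^3\tau_{\kk'}+\bO(\eta M^3),\quad H_\kk=\psi_1^2H_{\kk'}+\bO(\eta M^4).
\]
It remains to identify the fifth root of unity. The same computation applies to $\iota$ for all real $k_3'\ge k_3$. Since $\iota$ is continuous in $k_3'$ and is the identity for $k_3'=k_3$, we have $\iota'(0)=1+\bO(\eta M)$. By \eqref{displace}, $\psi-\iota=\bO(M)$. Evaluating this at a large fixed multiple of $M$ shows that $\psi_1$ is also near $1$. Thus $\psi_1=1+\bO(\eta M)$, and the Cauchy criterion completes the proof.
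\end{proof}

\subsection{Asymptotic formulae}
Write $\langle\tau\rangle:=1+|\tau|$.

\begin{theorem}[Tritronqu\'ee asymptotics through the poles and on a growing domain]\label{thm:corner}
Fix $R>0$. Uniformly for all $n\ge1$ and all $t$ such that $t\in\overline{T_n}$ or $|\tau|\le R$,
\begin{equation}\label{corner}
\big[\langle\tau\rangle^{-1/2}Y_n(\tau),\,\langle\tau\rangle^{-1/2}Y(\tau)\big]=\bO\big(m^{-2/5}\langle\tau\rangle^{7/4}\big).
\end{equation}
The right side tends to zero when $\tau=o(m^{8/35})$. On compact sets free of poles of $Y$,
\begin{equation}\label{corner-u}
u_{n+1},\ u_n=p\big(1+\eta Y(\tau)\pm\tfrac12\eta^{3/2}Y'(\tau)+\bO(m^{-4/5})\big),
\end{equation}
with the upper sign for $u_{n+1}$.
\end{theorem}
\begin{proof}
We may assume that $\eta\langle\tau\rangle^{7/4}$ is small. By Lemma~\ref{lem:cover}, $t$ lies in a rectangle $\mathcal R_\kk(R')$ with $R'$ fixed, $k_3$ largest, and $M^2\asymp\langle\tau\rangle$. (If $|\tau|\le R$, take $\kk=(0,0,n-1)$.) The invariants of \eqref{cubic} are
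\[
\lambda^4g_2=-2\tau_\kk+\bO(\eta M^3),\qquad\lambda^6g_3=-H_\kk+\bO(\eta M^4).
\]
Let $k_3\to\infty$ in \eqref{laurent-w} and \eqref{Yn}, and use \eqref{known}. We find that
\[
Y(\tau_\infty+s)=s^{-2}-\tfrac1{10}\tau_\infty s^2-\tfrac16s^3-\tfrac1{28}H_\infty s^4+\cdots.
\]
Return to the given label, for which $|\ell/\lambda|\asymp M^{-1/2}$, and compare
\[
W(s)=(\ell/\lambda)^2Y_n(\tau_\kk+\ell s/\lambda)\qquad\text{with}\qquad W_\infty(s):=(\ell/\lambda)^2Y(\tau_\infty+\ell s/\lambda).
\]
The second function solves \eqref{W} with $\varepsilon_1=0$ and $\varepsilon_2=(\ell/\lambda)^5$. By Lemma~\ref{lem:corner}, the four parameters of the two Laurent series differ by $\bO(\eta M)$.

We repeat the two steps of the proof of Theorem~\ref{thm:uniform}. For bounded $s$ we get $[W,W_\infty]=\bO(\eta M)$. The constant is uniform, since for large $\kappa$ both functions are close to $P$, and for bounded $\kappa$ only finitely many poles $\tau_\infty$ occur. For $1\le X=|\Re s|\le\frac12\log(1/|q|)+R'+1$ with $|q|$ small, we know that $12W-1$ and $W'$ are $\bO(e^{-X}+|q|e^X)$. So $E:=W-W_\infty$ satisfies
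\[
|E'''-E'|\lesssim(e^{-X}+|q|e^X+\|E\|)\|E\|+\eta M.
\]
Gronwall's inequality gives $\|E\|\lesssim\eta Me^X\lesssim\eta M^{9/4}$, which is small.

Finally, the difference $\tau_\kk-\tau_\infty$ amounts to a shift of $s$ by $\bO(\eta M^{7/2})$, and $W$ has bounded spherical derivative on the rectangle. The total error is $\bO(\eta M^{7/2})$, which is \eqref{corner}. Formula \eqref{corner-u} follows on inserting $b_n=-p^2(1-\eta Y_n-\eta^2\tau/6)$ and $N=8p^3$ into \eqref{backlund}.
\end{proof}

\appendix
\section{Proofs of the geometric lemmas}
\subsection{Proof of Lemma~\ref{lem:size}}\label{app:size}
For any monic quartic, the flat distance satisfies
\begin{equation}\label{distance}
\dist(z,z')\asymp r\prod_{i=0}^3(r+|z-e_i|)^{1/2},\qquad r=|z-z'|.
\end{equation}
The straight segment gives the upper bound. For the lower bound, note that any path from $z$ to $z'$ meets each circle about $z$ of radius less than $r$. At least half of these radii differ from every $|z-e_i|$ by $r/16$ or more, and on those circles $|V|\gtrsim\prod(r+|z-e_i|)$.

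By construction, $\dist(e_i,e_j)\asymp|\nu_j|$ for $0\le i<j$. Put $r_j:=|e_j-e_0|$. Taking $z=e_0$ in \eqref{distance} gives $r_1\lesssim r_2\lesssim r_3$, and then
\[
|\nu_3|\asymp r_3^3,\qquad|\nu_2|\asymp r_2^{5/2}r_3^{1/2},\qquad|\nu_1|\asymp r_1^2r_2^{1/2}r_3^{1/2}.
\]
This proves \eqref{flat} and the first three claims in \eqref{roots}. Taking $z=e_j$ gives $|e_i-e_j|\asymp r_j$ for $i<j$.

The last two claims in \eqref{roots} are trivial unless $\delta/D$ is small. Let $z_0$ be the centroid of $e_0,e_1,e_2$. Then
\[
V_\nu=\big((z-z_0)^3+A_2(z-z_0)+A_3\big)(z+3z_0),\qquad A_i=\bO(\delta^i),
\]
so that $\hat a=A_2-6z_0^2$ and $N=8z_0^3+2z_0A_2+A_3$. At $\nu=(0,0,N/2)$ we have $z_0=p$ by reflection symmetry. Hence
\begin{equation}\label{A2}
z_0=p+\bO(\delta^2/D),\qquad\hat a-t_c=2A_2+\bO(\delta^3/D).
\end{equation}

The differences of the roots of $4v^3-g_2v-g_3$ are $\pm\frac14(e_0-e_j)(e_{j+1}-e_{j+2})$. Their sizes are $Dr_1$, $D\delta$, and $D\delta$. For every lattice the largest difference is comparable to $|\ell|^{-2}$, and $|\ell^{12}(g_2^3-27g_3^2)|\asymp|q|$. This gives the claims about $\ell$ and $q$.

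Finally, $|\omega_j|\le\int|d\zeta|/|V_\nu|$ along the $j$th link. Consider a point of the link at flat distance $\rho$ and Euclidean distance $r$ from the nearer end. By \eqref{distance}, $|V_\nu|\asymp\rho^2/r^2$ there. Near $e_0$ and $e_1$ we have $r\asymp r_1(\rho/|\nu_1|)^{2/3}$ for $\rho\lesssim|\nu_1|$. Farther from $e_0$ on the second link we have $r^2\asymp|\ell|\rho$. Near $e_2$ we have $r\asymp\delta(\rho/|\nu_2|)^{2/3}$. Since $r_1^2/|\nu_1|\asymp\delta^2/|\nu_2|\asymp|\ell|$, integration gives the upper bounds for $\omega_1$ and $\omega_2$. The bound $|\omega_1|\ge2\pi|\ell|$ holds by definition.\qed

\subsection{Proof of Lemma~\ref{lem:boundary}}\label{app:boundary}
After rescaling, the description of $\partial T$ in \cite[\S2]{BM2} reads as follows. Each point $a$ of the edge of $T_n$ that crosses the positive real axis carries a quartic
\[
V=(z-z_*)^2(z^2+2z_*z+3z_*^2+a),\qquad4z_*^3+2az_*+N=0,
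\]
which depends continuously on $a$ and respects conjugation. The integral of $\sqrt V$ from a simple zero to $z_*$ is imaginary. The three zeros are distinct except at the two corners, where $z_*$ absorbs one simple zero.

Since $N$ is real, the function $|\Re\int_{z_*}^z\sqrt V|$ is single-valued and vanishes at all zeros of $V$. The critical vertical trajectories of a polynomial differential cut the plane into half-planes and strips \cite{St}. Here there can be no strip, because this function would vanish on both of its sides. The critical trajectories therefore form a tree with six faces, which moves by an isotopy along the open edge.

At the real point of the edge, $z_*$ is real, the simple zeros are conjugate, and $V\ge0$ on $\mathbb R$. So the tree joins $z_*$ to the simple zeros by two conjugate arcs, which are adjacent at $z_*$. This is either the tree of $\Sigma(\nu)$ with $\nu_3=0$, or its image under $z\mapsto-z$. The second possibility is excluded by the sign of the coefficient of $z$, and the value of that coefficient gives $\nu\in\Delta$. Thus $V=V_\nu$ with $\nu_3=0$ along the whole edge. At one end $\nu_1$ vanishes, and by symmetry $\nu_2$ vanishes at the other. So the continuous map $a\mapsto\nu$ takes the edge onto this side of $\Delta$, and $\hat a$ is its inverse. The other two sides follow by rotation.\qed

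\subsection{Proof of Lemma~\ref{lem:cover}}\label{app:cover}
The set $\hat a(\operatorname{int}\Delta)$ lies in $T_n$ by \eqref{inside}. It is open by \eqref{da} and closed in $T_n$ by Lemma~\ref{lem:boundary}. Hence it equals $T_n$. The rectangles are closed and finite in number, so it suffices to cover $t=\hat a(\nu)$ with $0<\nu_1\le\nu_2\le\nu_3$. Fix a large absolute constant $K$.

Suppose first that $\nu_2\le K(1+\nu_1)$. Choose a label whose point $\nu^0=(k_j+\frac12)_j$ is at bounded distance from $\nu$. At the point $(1-\theta)\nu+\theta\nu^0$, all three periods are $\bO(|\ell(\nu^0)|\theta^{-1/5}\log(2/\theta))$ by \eqref{periods}. Integrating \eqref{da} from $\nu$ to $\nu^0$ and on to $\nu^*$ gives $|t-a^*|\lesssim|\ell|$.

Suppose next that $\nu_2>K(1+\nu_1)$. Let $k_1:=\lfloor\nu_1\rfloor$ and $L:=\log(\nu_2/(k_1+1))$. Consider points $\nu'$ with $\nu_1'$ between $\nu_1$ and $k_1+\frac12$ and with $|\nu_2'-\nu_2|\le\nu_2^{1/2}$. Any period that is not a multiple of $2\pi i\ell$ has modulus at least $|\ell|\log(1/|q|)$. So by \eqref{periods}, $\omega_1=\pm2\pi i\ell$ at these points, and
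\[
|\Re(2\pi i\omega_2/\omega_1)|=\log(1/|q|)=\log(\nu_2/\nu_1')+\bO(1).
\]
Cauchy's estimate in $\nu_2$, together with \eqref{da}, gives
\[
|\partial_{\nu_2}\omega_1|\lesssim|\ell|/\nu_2,\qquad|\partial_{\nu_1}\omega_1|=|\partial_{\nu_2}\omega_2|\lesssim|\ell|\log(1/|q|)/\nu_2.
\]
Thus $\omega_1$ is constant up to a factor $1+\bO(\nu_2^{-1/2})$. Put $s:=2\pi i(\hat a(\nu')-t)/\omega_1(\nu)$. Moving $\nu_1'$ to $k_1+\frac12$, a distance of at most $\frac12$, produces $|s|\lesssim L$ and $|\Re s|\le\frac12L+\bO(1)$. When $\nu_2'$ varies, $ds=\pm2\pi i(1+\bO(\nu_2^{-1/2}))\,d\nu_2'$. So a real change of $\nu_2'$ by $\bO(L)$, ending at a half-integer, makes $\Im s$ bounded and changes $\Re s$ by $\bO(1)$. We have now reached a label. Passing to its point $\nu^*$ changes $s$ by $\bO(1)$, and there $\log(1/|q|)=L+\bO(1)$. This proves the covering property.

For the second assertion, we claim that $|\hat a(\nu)-t_c|\asymp\delta^2$ for real $\nu$ with $\nu_1\le\nu_2\le\nu_3$, and that the other two corners are at distance $\asymp D^2$. By Lemma~\ref{lem:boundary} and \eqref{inside}, only the vertices of $\Delta$ are mapped to corners. Scaling and compactness therefore reduce the claim to the case $\delta/D\to0$, where by \eqref{A2} we need $|A_2|\gtrsim\delta^2$. If this failed along a sequence, then $e_0,e_1,e_2$ would tend, after rescaling, to the vertices of an equilateral triangle. The ratio of the integrals of $\sqrt{V_\nu}$ along two of its sides would tend to a nonreal sixth root of unity. This is impossible, since both integrals are imaginary.

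For $t\in\mathcal R_\kk(R)$ and $\nu_j=k_j+\frac12$, we have $|t-\hat a(\nu)|\lesssim\delta^2\kappa^{-1}\log(2+\kappa)$. The assertion follows from $\delta^2=N^{2/3}(\kappa/N)^{4/5}$ and \eqref{x}.\qed

\end{document}
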